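\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{example}[lemma]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\title{Asymptotic diagonalization of Hankel operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the spectrum of a positive Hankel operator $H$ from its sigma-function $\sigma$, the inverse Laplace transform of its kernel, up to exponentially small errors. The function $\sigma$ is assumed to be analytic in a sector and to have power asymptotics at zero and at infinity. The eigenvalues $e^{-E_n}$ obey the rule $\cN(E_n)=n-1/2+O(e^{-\delta\sqrt n})$ with an explicit quadratic polynomial $\cN$. The function $\ln\det(I+e^\mu H)$ equals an explicit cubic polynomial up to $O(e^{-\delta\mu})$; its constant term contains a quadratic functional of $\ln\sigma$, as in the strong Szeg\H o theorem. Both results hold for general products of a function of the coordinate and a function of the momentum with exponential tails. As a particular case we prove the Airy formula for the partition function of the ABJM model, including the conjectured value of its constant factor.
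\end{abstract}

\maketitle

\section{Introduction}

{\bf 1.1.}
Let $H$ be the Hankel operator in $L^2(\R_+)$ with sigma-function $\sigma$, that is,
\begin{equation}\label{H}
(Hf)(t)=\int_0^\infty h(t+s)f(s)ds,\qquad h(t)=\int_0^\infty e^{-t\lambda}\sigma(\lambda)d\lambda .
\end{equation}
D.~R.~Yafaev showed in \cite{Y} that $H={\sf L}^*\sigma{\sf L}$, where $\sf L$ is the Laplace transform, and deduced that $\sigma$ determines the numbers of positive and of negative eigenvalues of $H$. This quasi-diagonalization does not locate the eigenvalues, because $\sf L$ is far from being unitary. Our aim is to recover the eigenvalues themselves from $\sigma$.

Suppose that $\sigma$ is positive on $\R_+$, holomorphic in a sector $|\arg\lambda|<\vartheta$, and that in this sector
\begin{equation}\label{sig}
\begin{aligned}
\sigma(\lambda)&=\gamma_0\lambda^{a_0}\big(1+O(|\lambda|^\varkappa)\big),&&\lambda\to0,\\
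\sigma(\lambda)&=\gamma_\infty\lambda^{-a_\infty}\big(1+O(|\lambda|^{-\varkappa})\big),&&\lambda\to\infty,
\end{aligned}
\end{equation}
with positive $\gamma_j$, $a_j$, $\varkappa$. Then $H$ is positive and trace class. We prove (Theorem~\ref{Hank}) that its eigenvalues $e^{-E_1}\geq e^{-E_2}\geq\cdots$ satisfy
\begin{equation}\label{BS}
\cN(E_n)=n-\tfrac12+O(e^{-\delta\sqrt n})
\end{equation}
for some $\delta>0$, where
\begin{equation}\label{NH}
\cN(E)=\sum_{j=0,\infty}\Big(\frac{(E+\ln 2\pi\gamma_j)^2}{2\pi^2a_j}+\frac{a_j-a_j^{-1}}{24}\Big)+\frac1{\pi^2}\int_0^\infty\ln\frac{\sigma(\lambda)}{\sigma_{\rm as}(\lambda)}\,\frac{d\lambda}{\lambda}.
\end{equation}
Here $\sigma_{\rm as}(\lambda)$ equals $\gamma_0\lambda^{a_0}$ for $\lambda<1$ and $\gamma_\infty\lambda^{-a_\infty}$ for $\lambda>1$. The eigenfunctions are found with the same accuracy. If $\sigma$ is only continuous, \eqref{BS} holds with the remainder $o(1)$.

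For instance, the Hankel matrix with entries $\int_{-1}^1y^{j+l}(1-y^2)^\alpha dy$, $j,l\geq0$, where $\alpha>0$, has the eigenvalues
\begin{equation}\label{Cat}
2\pi\,4^\alpha\exp\Big(-\pi\sqrt{\alpha\big(n-\tfrac12\big)+\tfrac{\alpha^2}4+\tfrac1{12}}\,\Big)\big(1+O(e^{-\delta\sqrt n})\big).
\end{equation}

\medskip

{\bf 1.2.}
Let $X$ be multiplication by $x$ and $D=-id/dx$ in $L^2(\R)$. By Theorem~4.3 of \cite{Y}, if $\sigma$ is bounded, then $H$ is unitarily equivalent to $v(D)\sigma(e^{-X})v(D)$ with $v(\xi)^2=\pi/\cosh\pi\xi$. Hence $H$ has the same eigenvalues as the operator
\begin{equation}\label{A}
A=e^{-U(X)/2}e^{-T(D)}e^{-U(X)/2}
\end{equation}
with
\begin{equation}\label{UT}
U(x)=-\ln\sigma(e^{-x}),\qquad T(\xi)=\ln(\pi^{-1}\cosh\pi\xi).
\end{equation}
We treat all operators \eqref{A} of the following class.

\begin{assumption}\label{as}
The functions $U$, $T$ are real on $\R$ and holomorphic in a strip around $\R$. In this strip, as $\Re y\to\pm\infty$,
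\[
U(y)=\pm a_\pm y+c_\pm+O(e^{-\varkappa|y|}),\qquad T(y)=\pm b_\pm y+d_\pm+O(e^{-\varkappa|y|}),
\]
where $a_\pm$, $b_\pm$ and $\varkappa$ are positive.
\end{assumption}

For $b>0$ we set
\begin{equation}\label{E}
\cE_b[U]=\frac1{8\pi^2}\iint U(x)U''(y)\ln\big(1-e^{-2\pi|x-y|/b}\big)dxdy .
\end{equation}
Our second result (Theorem~\ref{det}) is that, as $\mu\to+\infty$,
\begin{multline}\label{J}
\ln\det(I+e^\mu A)=\frac1{2\pi}\iint\ln\big(1+e^{\mu-U(x)-T(\xi)}\big)dxd\xi\\
+\frac{(a_++a_-)(b_++b_-)}{48\pi}\,\mu+\sum_\pm\big(\cE_{b_\pm}[U]+\cE_{a_\pm}[T]\big)+O(e^{-\delta\mu}).
\end{multline}
The integral here is a cubic polynomial in $\mu$ up to an exponentially small term. No semi-classical parameter is present: the second line contains all quantum corrections that are not exponentially small. Since $4\pi b\,\cE_b[U]$ is the quadratic form of the Fourier multiplier $(b\xi/2)\coth(b\xi/2)-1$, formula \eqref{J} may be regarded as a strong Szeg\H o theorem for Hankel operators.

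\medskip

{\bf 1.3.}
The leading term of $E_n$, of order $\sqrt n$, for Hankel matrices such as those in \eqref{Cat} is due to H.~Widom \cite{W2}; see \cite{W1} for other integral operators. A.~Pushnitski and D.~R.~Yafaev \cite{PY} obtained Weyl asymptotics for Hankel operators whose eigenvalues decay like a power of $n$. A.~Laptev, L.~Schimmer and L.~Takhtajan \cite{LST} found the leading term of the spectral asymptotics for functional-difference operators associated with mirror curves. The inverses of the basic operators of this kind have the form \eqref{A}, see \cite{KM,KMZ}. In special cases spectral equations have been derived from the difference equation itself, as in \cite{KS}. We do not know of earlier general results with the precision of \eqref{BS} or \eqref{J}.

Much more has been predicted in physics. The partition function of the ABJM model \cite{ABJM} on the sphere reduces \cite{KWY,MP} to the integral
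\begin{equation}\label{Z}
Z_N(k)=\frac1{N!}\int_{\R^N}\prod_{i<j}\tanh^2\frac{x_i-x_j}2\,\prod_{j=1}^N\frac{dx_j}{8\pi\cosh(kx_j/2)}.
\end{equation}
These numbers are the Taylor coefficients of $\det(I+\kappa H)$ for the Hankel operator with $\sigma(\lambda)=(2\pi)^{-1}(\lambda^{k/2}+\lambda^{-k/2})^{-1}$. H.~Fuji, S.~Hirano and S.~Moriyama \cite{FHM}, and M.~Mari\~no and P.~Putrov \cite{MP}, found by formal expansions that $Z_N(k)$ is given by an Airy function of $N$ to all orders in $1/N$. The constant factor $e^{{\sf A}(k)}$ in front of it was conjectured in \cite{HH} and put in \cite{HO} in the form
\begin{equation}\label{Ak}
{\sf A}(k)=\frac{2\zeta(3)}{\pi^2k}\Big(1-\frac{k^3}{16}\Big)+\frac{k^2}{\pi^2}\int_0^\infty\frac{x\ln(1-e^{-2x})}{e^{kx}-1}dx .
\end{equation}
We prove that, for every $k>0$ and with ${\sf C}=2/(\pi^2k)$,
\begin{equation}\label{Airy}
Z_N(k)={\sf C}^{-1/3}e^{{\sf A}(k)}\Ai\Big({\sf C}^{-1/3}\big(N-\tfrac1{3k}-\tfrac k{24}\big)\Big)\big(1+O(e^{-\delta\sqrt N})\big).
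\end{equation}
The analogous prediction of \cite{MN} for a larger family of models is proved too. The conjectures of \cite{GHM} also describe the exponentially small terms; we do not compute these. Neither do we treat sigma-functions with zeros or with faster than power decay, such as those of the compact quasi-Carleman operators of \cite{Y}.

\medskip

{\bf 1.4.}
Let us explain the proof informally. We study the Fermi operator $Q=e^\mu A(I+e^\mu A)^{-1}$. It is close to $I$ inside the curve $U(x)+T(\xi)=\mu$ and to $0$ outside. For large $\mu$ this curve looks like a quadrilateral, and near each of its points at least one of the functions $U$, $T$ is almost linear. This picture is due to \cite{MP}. If one of the functions is exactly linear, then $Q$ can be diagonalized explicitly. For special functions this is a familiar property of the quantum dilogarithm, used in \cite{KM}.

The difficulty is to justify the replacement of $U$ or $T$ by a linear function, which changes $A$ by an unbounded operator. To overcome it, we realize $Q$ as a block of an orthogonal projection that makes sense for all $U$, $T$ with bounded derivatives. A version of the Combes--Thomas argument \cite{CT} shows that this projection depends on $U$ and $T$ locally in phase space, uniformly in $\mu$. The constant in \eqref{J} is then found by deforming $U(x)$ into $U(\eta x)$, with $\eta$ decreasing from $1$ to a value exponentially small in $\mu$. The eigenfunctions are obtained by gluing four explicit solutions.

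\medskip

{\bf 1.5.}
The paper is organized as follows. Locality is established in Section~2, and the solvable cases are studied in Section~3. Formula \eqref{J} is proved in Section~4. Section~5 deals with eigenvalues and eigenfunctions. In Section~6 we return to Hankel operators and prove \eqref{BS} and \eqref{Airy}.

We put $F(t)=(1+e^{-t})^{-1}$ and $[t]_+=\max\{t,0\}$. The Fourier transform is $\hat u(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}u(x)dx$. Integrals without limits are taken over the whole space. The positive constants $C$, $c$, $\delta$, $\ve$ may change from one formula to another.

\section{Locality of the Fermi operator}

Here we associate a projection with a pair of functions and estimate its dependence on them.

\medskip

{\bf 2.1.}
Fix $K\geq1$ and let $S=\{y:|\Im y|<1/K\}$. We call a function $\vp$ \emph{admissible} if it is real on $\R$, holomorphic in $S$, and $|\vp'|\leq K$ in $S$. Until Corollary~\ref{dens}, $\vp$ and $T$ are arbitrary admissible functions, and all constants depend on $K$ only.

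Let $\cG$ be the set of entire functions that decay faster than any exponential in every horizontal strip. It is invariant under the Fourier transform. Denote by $\cM(\vp,T)$ the closure in $L^2(\R)\oplus L^2(\R)$ of the set of pairs
\[
(e^{\vp(X)/2}u,\,e^{T(D)/2}u),\qquad u\in\cG .
\]
This subspace is unchanged if the same constant is added to $\vp$ and $T$.

\begin{lemma}\label{perp}
We have $\cM(\vp,T)^\perp=\diag(I,-I)\,\cM(-\vp,-T)$.
\end{lemma}

\begin{proof}
The two subspaces $\cM(\vp,T)$ and $\diag(I,-I)\cM(-\vp,-T)$ are clearly orthogonal. Let $(v,w)$ be orthogonal to the second one, so that $(v,e^{-\vp(X)/2}f)=(w,e^{-T(D)/2}f)$ for $f\in\cG$. For $\tau>0$ the function $u_\tau=e^{-\tau D^2}e^{-\tau X^2}e^{-\vp(X)/2}v$ belongs to $\cG$, and
\begin{align*}
e^{\vp(X)/2}u_\tau&=\big(e^{\vp(X)/2}e^{-\tau D^2}e^{-\vp(X)/2}\big)e^{-\tau X^2}v,\\
e^{T(D)/2}u_\tau&=e^{-\tau D^2}\big(e^{T(D)/2}e^{-\tau X^2}e^{-T(D)/2}\big)w .
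\end{align*}
The first operator in brackets has the heat kernel multiplied by $e^{(\vp(x)-\vp(y))/2}$. Since $\vp$ is Lipschitz, it tends strongly to $I$ as $\tau\to0$. So does the second one. Hence $(v,w)\in\cM(\vp,T)$.
\end{proof}

Let $\Pi=\Pi(\vp,T)$ be the orthogonal projection onto $\cM(\vp,T)$, and let $Q=\Pi_{11}$, $R=\Pi_{21}$ be its blocks. Then $R^*R=Q-Q^2$, and $Q(-\vp,-T)=I-Q(\vp,T)$ by Lemma~\ref{perp}. Under Assumption~\ref{as}, $\cM(\mu-U,T)$ is the graph, over the second component, of the bounded operator $e^{(\mu-U(X))/2}e^{-T(D)/2}$. Therefore
\begin{equation}\label{Q}
Q(\mu-U,T)=e^\mu A(I+e^\mu A)^{-1}.
\end{equation}

If admissible functions $\vp_j$, $T_j$ converge pointwise to $\vp$, $T$, then the vectors generating the subspace and its complement converge. Hence $\Pi(\vp_j,T_j)\to\Pi(\vp,T)$ strongly. If $\vp_1-\vp$ and $T_1-T$ are bounded, then $\cM(\vp_1,T_1)=G\cM(\vp,T)$ with $G=\diag(e^{(\vp_1-\vp)(X)/2},e^{(T_1-T)(D)/2})$, so that
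\begin{equation}\label{PG}
\Pi(\vp_1,T_1)=G\Pi\big(I+\Pi(G^2-I)\Pi\big)^{-1}\Pi G .
\end{equation}
In particular, along a path with bounded velocities $\dot\vp$, $\dot T$,
\begin{equation}\label{Qdot}
\dot Q=\tfrac12(I-Q)\dot\vp(X)Q+\tfrac12Q\dot\vp(X)(I-Q)-R^*\dot T(D)R .
\end{equation}

\medskip

{\bf 2.2.}
For $z=(x,\xi)\in\R^2$ put $e_z(y)=\pi^{-1/4}e^{i\xi y-(y-x)^2/2}$. Recall that $I=(2\pi)^{-1}\int(\cdot,e_z)e_zdz$. We write
\[
B[z,z']=(Be_{z'},e_z),\qquad \Delta(z)=\vp(x)-T(\xi).
\]
If $m$ is holomorphic in $S$, a shift of the contour of integration gives
\begin{equation}\label{mult}
|m(X)[z,z']|\leq Ce^{-\ve|z-z'|}\sup_{y\in S}e^{-|y|}|m(x+y)| .
\end{equation}
The same holds for $m(D)$, with $\xi$ in place of $x$.

\begin{lemma}\label{decay}
For all $z,z'\in\R^2$,
\begin{gather*}
|Q[z,z']|\leq Ce^{-\ve|z-z'|-\ve[-\Delta(z)]_+},\qquad
|(I-Q)[z,z']|\leq Ce^{-\ve|z-z'|-\ve[\Delta(z)]_+},\\
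|R[z,z']|\leq Ce^{-\ve|z-z'|-\ve|\Delta(z)|}.
\end{gather*}
\end{lemma}

\begin{proof}
Since $\Delta$ is Lipschitz, it suffices to prove the decay in $z-z'$ and the decay in $\Delta$ separately and to take geometric means.

For real $y$ we have $\Pi_y:=e^{iyD}\Pi e^{-iyD}=\Pi(\vp(\cdot+y),T)$. By \eqref{PG}, $\Pi_y$ extends to a bounded holomorphic function in a disc $|y|<2\ve$ in which $\|G^2-I\|\leq1/2$. For each block the identity
\[
\Pi_{jk}[z,z']=\big((\Pi_y)_{jk}e^{iyD}e_{z'},e^{i\bar yD}e_z\big)
\]
extends to this disc too. Taking $y=\pm i\ve$, we get $|\Pi_{jk}[z,z']|\leq Ce^{-\ve|\xi-\xi'|}$. Conjugation by $e^{iyX}$ gives the decay in $x-x'$.

Next, let $\tilde\vp$ be the convolution of $\vp$ with the standard Gaussian density. It is entire, and $|\tilde\vp(x+iy)-\vp(x)|\leq C$ for real $x$ and $|y|\leq K$. Let $u\in\cG$ and
\[
v=e^{\vp(X)/2}u,\qquad \tilde v=e^{\tilde\vp(X)/2}u,\qquad w=e^{T(D)/2}u,\qquad \|v\|^2+\|w\|^2=1.
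\]
The Fourier transform of $e^{\tilde\vp/2}e_z$ at a point $\xi'$ is bounded by $Ce^{\vp(x)/2-K|\xi'-\xi|}$. Hence
\[
|(\tilde v,e_z)|=|(w,e^{-T(D)/2}e^{\tilde\vp(X)/2}e_z)|\leq Ce^{\Delta(z)/2}.
\]
Also $\|\tilde v\|\leq C$. Applying \eqref{mult} to the bounded function $m=e^{(\vp-\tilde\vp)/2}$, we find that $|(v,e_z)|\leq Ce^{-\ve[-\Delta(z)]_+}$. The supremum of the left-hand side over $u$ equals $\|Q^{1/2}e_z\|$. Passing to the pair $(-\vp,-T)$, we obtain $\|(I-Q)^{1/2}e_z\|\leq Ce^{-\ve[\Delta(z)]_+}$. Finally, $\|Re_z\|$ does not exceed either of these two norms.
\end{proof}

\medskip

{\bf 2.3.}
Let $(\vp_0,T_0)$ and $(\vp_1,T_1)$ be admissible pairs. The index $t\in[0,1]$ refers to the pair $(1-t)(\vp_0,T_0)+t(\vp_1,T_1)$. Put
\[
\omega(z)=\sup_{y\in S}e^{-\ve|y|}|(\vp_1-\vp_0)(x+y)|+\sup_{y\in S}e^{-\ve|y|}|(T_1-T_0)(\xi+y)| .
\]

\begin{lemma}\label{loc}
If $\ve=\ve(K)$ is small enough, then
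\[
|(Q_1-Q_0)[z,z']|\leq C\omega(z)e^{-\ve|z-z'|}\int_0^1e^{-\ve|\Delta_t(z)|}dt .
\]
\end{lemma}

\begin{proof}
Suppose first that $\vp_1-\vp_0$ and $T_1-T_0$ are bounded. In each term of \eqref{Qdot} we insert the resolution of the identity on both sides of the middle factor and apply \eqref{mult} and Lemma~\ref{decay}. The two outer factors together provide the decay in $|\Delta_t|$. Since $\omega(z'')\leq e^{\ve|z-z''|}\omega(z)$ and $\Delta_t$ is Lipschitz, we obtain
\[
|\dot Q_t[z,z']|\leq C\omega(z)e^{-\ve|z-z'|-\ve|\Delta_t(z)|},
\]
provided $\ve$ is small compared with the exponents in those estimates. It remains to integrate over $t$.

In the general case we multiply both differences by $e^{-\tau y^2}$. For small $\tau$ the resulting pairs are admissible with $CK$ in place of $K$, and $\omega$ increases by at most a constant factor. Then we let $\tau\to0$ and use the strong continuity of $\Pi$.
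\end{proof}

Now let $T$ satisfy Assumption~\ref{as}; constants may depend on it. Then
\[
\int e^{-\ve|t-T(\xi)|}d\xi\leq Ce^{-\delta[-t]_+},\qquad t\in\R.
\]
By Lemma~\ref{decay}, the operator $Q$ has the continuous kernel
\begin{equation}\label{ker}
Q(y,y')=(2\pi)^{-2}\iint Q[z,z']e_z(y)\overline{e_{z'}(y')}dzdz' .
\end{equation}
We call $\rho(x)=Q(x,x)\geq0$ the \emph{density} of the pair $(\vp,T)$. Substituting the estimate of Lemma~\ref{loc} into \eqref{ker}, we obtain the following result, in which $\omega$ depends on $x$ only.

\begin{corollary}\label{dens}
If $T_0=T_1=T$, then
\[
|\rho_1(x)-\rho_0(x)|\leq C\omega(x)\max_{j=0,1}e^{-\delta[-\vp_j(x)]_+}.
\]
\end{corollary}

\section{Two solvable cases}

In this section we diagonalize $Q$ when $\vp$ or $T$ is linear and deduce formulas for the density.

\medskip

{\bf 3.1.}
For real $b\neq0$ let $h_b$ and $m_b$ be the Fourier multipliers with the symbols
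\[
h_b(\xi)=\frac{b\xi/2}{\sinh(b\xi/2)},\qquad m_b(\xi)=\frac{b\xi}2\coth\frac{b\xi}2 .
\]
They are even in $b$. For $b>0$, $h_b$ is convolution with $(\pi/2b)\cosh^{-2}(\pi x/b)$, an even probability density with variance $b^2/12$. Hence, for admissible $\vp$, the function $h_b\vp$ is holomorphic for $|\Im y|<b/2+1/K$. It grows at most linearly in every smaller strip. Moreover,
\begin{equation}\label{ell}
(m_b-1)\vp=-\ell_b*\vp'',\qquad \ell_b(x)=-\frac b{2\pi}\ln(1-e^{-2\pi|x|/b}),\qquad\int\ell_b=\frac{b^2}{12}.
\end{equation}
This follows from the expansion
\begin{equation}\label{ell2}
\frac{m_b(\xi)-1}{\xi^2}=\sum_{n=1}^\infty\frac2{\xi^2+(2\pi n/b)^2}.
\end{equation}
Thus definition \eqref{E} reads $\cE_b[U]=(4\pi b)^{-1}\int U\,(m_b-1)U$.

\begin{lemma}\label{model}
Let the pair $(\vp,T)$ be admissible.

$1^0$ If $T(\xi)=b\xi+d$, $b\neq0$, then $Q=e^{i\theta(X)}F(-bD)e^{-i\theta(X)}$, where $\theta'=(m_b\vp-d)/b$.

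$2^0$ If $\vp(x)=t-ax$, $a\neq0$, then $Q=e^{-i\Theta(D)}F(-aX)e^{i\Theta(D)}$, where $\Theta'=(t-h_aT)/a$.
\end{lemma}

\begin{proof}
In case $1^0$ we may take $d=0$. Let $\psi$ be a real primitive of $b^{-1}h_b\vp$. The Fourier transform shows that
\[
\psi(x+ib/2)=\theta(x)+i\vp(x)/2,\qquad x\in\R,
\]
where $\theta$ is real and $\theta'=b^{-1}m_b\vp$. For $u\in\cG$ put $f(y)=e^{-i\psi(y+ib/2)}u(y)$. This function is holomorphic and rapidly decreasing in the closed strip between $\R$ and $\R-ib/2$. Since $(e^{bD/2}u)(x)=u(x-ib/2)$, we have
\[
e^{\vp/2}u=e^{i\theta}f,\qquad e^{bD/2}u=e^{i\psi}e^{bD/2}f .
\]
The subspace $\cM(0,T)$ is the graph of $e^{bD/2}$. Hence $\cM(\vp,T)\subset W\cM(0,T)$, where $W=\diag(e^{i\theta},e^{i\psi})$. The pair $(-\vp,-T)$ leads to the same unitary operator $W$. So, by Lemma~\ref{perp}, the inclusion is an equality, and
\[
\Pi_{11}=e^{i\theta}F(-bD)e^{-i\theta},\qquad \Pi_{22}=e^{i\psi}F(bD)e^{-i\psi}.
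\]

In case $2^0$ we pass to the Fourier representation, where $X=id/d\xi$, and interchange the two components. This gives case $1^0$ with $a$ in place of $b$ and $T-t$ in place of $\vp$. Now $\psi=-\Theta$, and the formula for $\Pi_{22}$ is the required one.
\end{proof}

\medskip

{\bf 3.2.}
From now on $T$ satisfies Assumption~\ref{as}, and $T_\pm(\xi)=\pm b_\pm\xi+d_\pm$. We take $K$ so large that $T$ is admissible and the assumption holds in a strip larger than $S$. The next assertion describes the density where $\vp$ is large.

\begin{lemma}\label{bulk}
Uniformly in admissible $\vp$ and $x\in\R$,
\[
\rho(x)=\frac1{2\pi}\sum_\pm\frac{(m_{b_\pm}\vp)(x)-d_\pm}{b_\pm}+O(e^{-\delta\vp(x)}).
\]
\end{lemma}

\begin{proof}
Put $Q_\pm=Q(\vp,T_\pm)$ and $B=Q-(Q_++Q_--I)$. For $\xi\geq0$ we write $B=(Q-Q_+)+(I-Q_-)$. Lemma~\ref{loc} applies to the first term with $\omega(z)\leq Ce^{-\delta\xi}$ and $\Delta_t(z)\geq\vp(x)-K\xi-C$. Lemma~\ref{decay} applies to the second one with $\Delta(z)=\vp(x)+b_-\xi-d_-$. The case $\xi\leq0$ is symmetric. Thus, with a smaller $\delta$,
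\[
|B[z,z']|\leq Ce^{-\delta\vp(x)-\delta|\xi|-\ve|z-z'|}.
\]
As in \eqref{ker}, $B$ has a continuous kernel, and $B(x,x)=O(e^{-\delta\vp(x)})$.

By Lemma~\ref{model}, the kernel of $Q_++Q_--I$ for $x\neq y$ is
\[
\sum_\pm\frac{\mp i\,e^{i\theta_\pm(x)-i\theta_\pm(y)}}{2b_\pm\sinh(\pi(x-y)/b_\pm)},\qquad \theta_\pm'=\pm\frac{m_{b_\pm}\vp-d_\pm}{b_\pm}.
\]
As $y\to x$, it tends to $(\theta_+'(x)-\theta_-'(x))/2\pi$.
\end{proof}

\medskip

{\bf 3.3.}
Let $\vp(x)=t-ax$ with $|a|\leq K$. Translations and the mapping $u(x)\mapsto\overline{u(-x)}$ commute with $D$. Therefore $\rho(x)=r_{|a|}(\vp(x))$ for some continuous function $r_{|a|}\geq0$. In particular,
\[
r_0(t)=(2\pi)^{-1}\int F(t-T(\xi))d\xi
\]
is the classical density. We put $q_a=r_a-r_0$ and $\beta=(b_++b_-)/48\pi$.

\begin{lemma}\label{wall}
For $0<a\leq K$ we have $|q_a(t)|\leq Ca^2e^{-\delta|t|}$ and
\[
\int q_a(t)dt=-\beta a^2,\qquad\int tq_a(t)dt=a^2\,\partial_a\cE_a[T].
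\]
\end{lemma}

\begin{proof}
Let $\vp(x)=-ax$, $0<s<1$ and $\tilde T=h_aT$. On $C_0^\infty(\R)$ we have
\[
e^{i\Theta(D)}e^{saX/2}=e^{saX/2}e^{i\Theta(D-ias/2)}.
\]
Here $|e^{i\Theta(\xi-ias/2)}|^2=e^{-T_s(\xi)}$, where
\[
T_s(\xi)=s\int_{-1/2}^{1/2}\tilde T(\xi+ias\tau)d\tau .
\]
By Lemma~\ref{model}, for real $\chi\in C_0^\infty(\R)$ the integral $\int\chi^2\rho\,e^{sax}dx$ is the squared Hilbert--Schmidt norm of $F(-aX)^{1/2}e^{saX/2}e^{i\Theta(D-ias/2)}\chi(X)$. Let $\chi$ increase to $1$. The squared Hilbert--Schmidt norm of $f(X)g(D)$ is $(2\pi)^{-1}\|f\|^2\|g\|^2$, and $\int F(t)e^{-st}dt=\pi/\sin\pi s$. This gives the Laplace transform of $r_a$. Subtracting that of $r_0$, we find that
\begin{equation}\label{Lap}
\int q_a(t)e^{-st}dt=\frac1{2\sin\pi s}\int\big(e^{-T_s(\xi)}-e^{-sT(\xi)}\big)d\xi .
\end{equation}

Uniformly in $a$, we have $\tilde T-T=O(a^2e^{-\delta|\xi|})$ and $\tilde T''=O(e^{-\delta|\xi|})$ in $S$. Hence, for complex $s$ with small real part,
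\[
|T_s(\xi)-sT(\xi)|\leq Ca^2|s|(1+|s|^2)e^{-\delta|\xi|+\delta K|s|},
\]
and we may assume that $\delta K<1/2$. The real parts of $T_s(\xi)$ and $sT(\xi)$ are $O(|\Re s|(1+|\xi|+|s|))$. It follows that the right-hand side of \eqref{Lap} is holomorphic and $O(a^2e^{-|s|})$ in a strip $|\Re s|\leq\delta_1$ that does not depend on $a$. Inverting the Laplace transform along the two boundary lines, we get the estimate on $q_a$.

Finally, $T_s=s\tilde T+O(|s|^3e^{-\delta|\xi|})$ as $s\to0$. Expanding \eqref{Lap} at $s=0$, we obtain
\begin{gather*}
\int q_a=-\frac1{2\pi}\int(\tilde T-T)=-\frac{a^2}{48\pi}\int T''=-\beta a^2,\\
\int tq_a(t)dt=\frac1{4\pi}\int(T^2-\tilde T^2)=\frac1{4\pi}\int T\,(1-h_a^2)T .
\end{gather*}
It remains to note that $\partial_a\big(a^{-1}(m_a-1)\big)=a^{-2}(1-h_a^2)$.
\end{proof}

\section{The Fredholm determinant}

Here we prove formula \eqref{J}. Assumption~\ref{as} is in force, and $K$ is chosen for $U$ in the same way as for $T$.

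\medskip

{\bf 4.1.}
For $0<\eta\leq1$ put $U_\eta(x)=U(\eta x)$ and $\vp=\mu-U_\eta$. These functions are admissible with the same $K$. Let $\rho$ be the density of $(\vp,T)$. For a function $f$ we write
\[
\Lambda f=\frac1{2\pi}\sum_\pm b_\pm^{-1}(m_{b_\pm}-1)f=-\ell*f''.
\]
By \eqref{ell}, the kernel $\ell$ is even and exponentially decaying, and $\int\ell=2\beta$. In particular, $(\Lambda U_\eta)(x)=O(e^{-\delta\eta|x|})$.

\begin{lemma}\label{glob}
Uniformly in $\mu\geq0$, $0<\eta\leq1$ and $\pm x\geq0$,
\[
\rho(x)-r_0(\vp(x))=-(\Lambda U_\eta)(x)+q_{\eta a_\pm}(\mu-c_\pm-\eta a_\pm|x|)+O(e^{-\delta\mu-\delta\eta|x|}).
\]
\end{lemma}

\begin{proof}
Suppose that $U_\eta(x)\leq\mu/2$. Then $\eta|x|\leq C(1+\mu)$, and the term with $q$ is $O(e^{-\delta\mu})$ by Lemma~\ref{wall}. It suffices to apply Lemma~\ref{bulk} to $\vp$ and to the constant function equal to $\vp(x)$, and to subtract.

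Suppose that $U_\eta(x)>\mu/2$. Then $\eta|x|\geq c\mu-C$, so that the term with $\Lambda$ is negligible. We apply Corollary~\ref{dens} to $\vp$ and $\vp_0(y)=\mu-c_\pm\mp\eta a_\pm y$. Since $\omega(x)\leq Ce^{-\delta\eta|x|}$, we get $\rho(x)=r_{\eta a_\pm}(\vp_0(x))+O(e^{-\delta\eta|x|})$. Also $r_0(\vp(x))=r_0(\vp_0(x))+O(e^{-\delta\eta|x|})$, because $r_0'$ is bounded.
\end{proof}

Let $A_\eta$ be operator \eqref{A} with $U_\eta$ in place of $U$. Put
\begin{gather*}
Y(\mu,\eta)=\ln\det(I+e^\mu A_\eta)-\frac1{2\pi}\iint\ln\big(1+e^{\mu-U_\eta(x)-T(\xi)}\big)dxd\xi,\\
Y_0(\mu,\eta)=\beta\eta(a_++a_-)\mu+\sum_\pm\big(\cE_{b_\pm}[U_\eta]+\cE_{\eta a_\pm}[T]\big).
\end{gather*}
We have to show that $Y(\mu,1)-Y_0(\mu,1)=O(e^{-\delta\mu})$. The determinant equals that of $I+e^{-T(D)/2}e^{\vp(X)}e^{-T(D)/2}$, and this operator is differentiable in $\mu$ and $\eta$ in the trace norm. Hence, by \eqref{Q},
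\begin{equation}\label{dY}
\partial_\mu Y=\int(\rho-r_0(\vp))dx,\qquad\partial_\eta Y=-\int w\,(\rho-r_0(\vp))dx,
\end{equation}
where $w(x)=\partial_\eta U_\eta(x)=xU'(\eta x)$.

\begin{lemma}\label{deta}
For $\mu\geq0$ and $0<\eta\leq1$ we have $\partial_\eta(Y-Y_0)=O(\eta^{-2}e^{-\delta\mu})$.
\end{lemma}

\begin{proof}
We substitute the formula of Lemma~\ref{glob} into \eqref{dY}. Since $|w(x)|\leq C|x|$, the remainder contributes $O(\eta^{-2}e^{-\delta\mu})$.

The first term contributes $\int w\Lambda U_\eta$. Put $\tilde U=\ell*U_\eta$. As $x\to\pm\infty$, up to exponentially small terms, $w=a_\pm|x|$ and $\tilde U=2\beta(\eta a_\pm|x|+c_\pm)$. Therefore
\[
\int(w\Lambda U_\eta-U_\eta\Lambda w)=\int(\tilde Uw''-w\tilde U'')=2\beta\sum_\pm a_\pm c_\pm .
\]
Since $\sum_\pm\cE_{b_\pm}[U_\eta]=\frac12\int U_\eta\Lambda U_\eta$, it follows that
\begin{equation}\label{c1}
\int w\Lambda U_\eta=\partial_\eta\sum_\pm\cE_{b_\pm}[U_\eta]+\beta\sum_\pm a_\pm c_\pm .
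\end{equation}

In the second term we replace $w$ by $a_\pm|x|$, change to the variable $t=\mu-c_\pm-\eta a_\pm|x|$, and extend the integration to all real $t$. By Lemma~\ref{wall}, the error is $O(\eta^{-2}e^{-\delta\mu})$, and the contribution of the half-line $\pm x\geq0$ is
\begin{equation}\label{c2}
-\frac{a_\pm}{(\eta a_\pm)^2}\int(\mu-c_\pm-t)q_{\eta a_\pm}(t)dt=\beta a_\pm(\mu-c_\pm)+\partial_\eta\cE_{\eta a_\pm}[T].
\end{equation}
The sum of \eqref{c1} and of the two expressions \eqref{c2} equals $\partial_\eta Y_0$.
\end{proof}

The initial condition is provided by the following estimate.

\begin{lemma}\label{small}
For $\mu\geq0$ and $0<\eta\leq1$ we have $|Y|+|Y_0|\leq C\eta(1+\mu)^2$.
\end{lemma}

\begin{proof}
The bound on $Y_0$ follows directly from \eqref{E}. To estimate $Y$, take any real $\mu$, fix $x$, and let $\vp_0$ be the linear function tangent to $\vp$ at $x$. Its slope is $O(\eta)$, and $\omega(x)\leq C\eta^2$ because $|\vp''|\leq C\eta^2$ in $S$. Corollary~\ref{dens} and Lemma~\ref{wall} yield
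\[
|\rho(x)-r_0(\vp(x))|\leq C\eta^2e^{-\delta[U(\eta x)-\mu]_+}.
\]
We insert this into the first formula \eqref{dY} and integrate in $\mu$ from $-\infty$, where $Y$ vanishes.
\end{proof}

\medskip

{\bf 4.2.}
Let $U_\infty(x)=a_\pm|x|+c_\pm$ for $\pm x>0$, and define $T_\infty$ similarly. The function
\begin{equation}\label{IU}
I_U(s)=\int e^{-sU}dx=\sum_\pm\frac{e^{-sc_\pm}}{a_\pm s}+\int(e^{-sU}-e^{-sU_\infty})dx
\end{equation}
extends meromorphically to a strip $-\delta\leq\Re s\leq1/2$. There it has a single pole, at $s=0$, and grows at most linearly. The same is true of $I_T$. We introduce the cubic polynomial
\begin{equation}\label{P}
P(\mu)=\Res_{s=0}\frac{e^{s\mu}I_U(s)I_T(s)}{2s\sin\pi s}+\beta(a_++a_-)\mu+\sum_\pm\big(\cE_{b_\pm}[U]+\cE_{a_\pm}[T]\big).
\end{equation}
Now we can prove our result on the determinant.

\begin{theorem}\label{det}
Under Assumption~\ref{as}, formula \eqref{J} holds as $\mu\to+\infty$. Moreover,
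\begin{equation}\label{JP}
\ln\det(I+e^\mu A)=P(\mu)+O(e^{-\delta\Re\mu})
\end{equation}
as $\Re\mu\to+\infty$, uniformly for $|\Im\mu|\leq\pi/2$.
\end{theorem}

\begin{proof}
Lemmas~\ref{deta} and \ref{small} show that, for every $\eta\in(0,1]$,
\[
|Y(\mu,1)-Y_0(\mu,1)|\leq C\eta^{-1}e^{-\delta\mu}+C\eta(1+\mu)^2 .
\]
Taking $\eta=e^{-\delta\mu/2}$, we get \eqref{J}. Next,
\[
\ln(1+e^t)=\frac1{2\pi i}\int_{\Re s=1/2}\frac{\pi e^{st}}{s\sin\pi s}ds .
\]
We substitute this into the integral in \eqref{J} and move the contour to $\Re s=-\delta$. This gives \eqref{JP} for real $\mu$.

For $t\geq0$ and $|y|\leq3\pi/4$ we have $|\ln(1+te^{iy})|\leq C\ln(1+t)$. So the holomorphic function $\ln\det(I+e^\mu A)-P(\mu)$ is $O(|\mu|^3)$ in the half-strip $\Re\mu\geq1$, $|\Im\mu|\leq3\pi/4$. The two constants theorem, applied in the rectangles $[t-1,t+1]\pm i[0,3\pi/4]$, yields \eqref{JP} with a smaller $\delta$.
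\end{proof}

\begin{corollary}\label{coef}
Let $\det(I+\kappa A)=\sum_{N\geq0}Z_N\kappa^N$ and $P(\mu)={\sf C}\mu^3/3+P_2\mu^2+P_1\mu+P_0$. Then, as $N\to\infty$,
\[
Z_N=\big(1+O(e^{-\delta\sqrt N})\big)\frac1{2\pi i}\int_{\Re\mu=\mu_N}e^{P(\mu)-N\mu}d\mu,
\]
where $\mu_N$ is the large positive root of $P'(\mu)=N$. If $P_2=0$, the last factor equals ${\sf C}^{-1/3}e^{P_0}\Ai({\sf C}^{-1/3}(N-P_1))$.
\end{corollary}

\begin{proof}
We use Cauchy's formula on the circle $\kappa=e^{\mu_N+iy}$, $|y|\leq\pi$. Note that $\mu_N$ and $P''(\mu_N)$ are of order $\sqrt N$, and
\[
\Re P(\mu_N+iy)=P(\mu_N)-P''(\mu_N)y^2/2 .
\]
For $|y|\leq\pi/2$ we apply \eqref{JP}. On the rest of the circle we use that the modulus of the determinant decreases with $|y|$, because $A\geq0$. Thus $Z_N$ differs from the integral over the line by $O(e^{P(\mu_N)-N\mu_N-\delta\sqrt N})$. By the saddle point method, the integral itself is of exact order $N^{-1/4}e^{P(\mu_N)-N\mu_N}$. The last assertion is the definition of the Airy function.
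\end{proof}

\section{Eigenvalues and eigenfunctions}

Let $e^{-E_1}\geq e^{-E_2}\geq\cdots$ be the eigenvalues of $A$. By \eqref{Q}, the operator $Q=Q(\mu-U,T)$ has the same eigenfunctions, with the eigenvalues $F(\mu-E_n)$. We construct approximate solutions of $Qv=v/2$ and then use Theorem~\ref{det} to show that no eigenvalues are missed.

\medskip

{\bf 5.1.}
Put
\begin{multline}\label{N}
\cN(E)=\frac1{2\pi}\sum_{i,j=\pm}\frac{(E-c_i-d_j)^2}{2a_ib_j}+\frac{(a_++a_-)(b_++b_-)}{48\pi}\\
-\frac{b_+^{-1}+b_-^{-1}}{2\pi}\int(U-U_\infty)dx-\frac{a_+^{-1}+a_-^{-1}}{2\pi}\int(T-T_\infty)d\xi .
\end{multline}
By \eqref{IU}, $\cN(E)=\Res_{s=0}\big((2\pi s)^{-1}e^{sE}I_U(s)I_T(s)\big)+\beta(a_++a_-)$. Since $\int F'(\mu-E)e^{sE}dE=e^{s\mu}\pi s/\sin\pi s$ for small $s$, we have
\begin{equation}\label{PN}
P'(\mu)=\int F'(\mu-E)\cN(E)dE .
\end{equation}

Let $\vp=\mu-U$ and $\vp_\pm(x)=\mu-c_\pm\mp a_\pm x$. We consider the four pairs
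\[
(\vp,T_+),\qquad(\vp_+,T),\qquad(\vp,T_-),\qquad(\vp_-,T)
\]
and label them by $j=1,2,3,4$, counted modulo $4$. The corresponding operators $Q_j$ are given by Lemma~\ref{model}; we normalize the phases by $\theta_j(0)=0$, $\Theta_j(0)=0$. Define tempered distributions $f_j$ by
\[
f_1=b_+^{-1/2}e^{i\theta_1},\quad \hat f_2=a_+^{-1/2}e^{-i\Theta_2},\quad f_3=b_-^{-1/2}e^{i\theta_3},\quad \hat f_4=a_-^{-1/2}e^{-i\Theta_4}.
\]
Each $Q_j$ preserves the Schwartz class, and $Q_jf_j=f_j/2$ because $F(0)=1/2$. The functions $g_j(z)=(f_j,e_z)$ are bounded uniformly in $\mu$, and
\begin{equation}\label{gj}
(2\pi)^{-1}\int(Q_j-I/2)[z,z']g_j(z')dz'=0 .
\end{equation}
Writing this identity once with $Q_j$ and once with $I-Q_j$, and using Lemma~\ref{decay}, we see that
\begin{equation}\label{gd}
|g_j(z)|\leq Ce^{-\delta|\Delta_j(z)|}.
\end{equation}

We introduce the sectors
\[
\Omega_1=\{\xi\geq|x|\},\quad\Omega_2=\{x>|\xi|\},\quad\Omega_3=\{\xi\leq-|x|\},\quad\Omega_4=\{x<-|\xi|\}.
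\]
Let $\Gamma_j$ be the coordinate quadrant containing the common boundary ray of $\Omega_j$ and $\Omega_{j+1}$.

\begin{lemma}\label{match}
Uniformly in $\mu$ and $z\in\Gamma_j$,
\[
g_j(z)=e^{i\Phi_j(\mu)}g_{j+1}(z)+O(e^{-\delta\min\{|x|,|\xi|\}})
\]
with real $\Phi_j$. The sum $\Phi=\Phi_1+\cdots+\Phi_4$ equals $2\pi(\cN+s_0)$ for some constant $s_0$.
\end{lemma}

\begin{proof}
Consider $\Gamma_1=\{x\geq0,\xi\geq0\}$ and write $a=a_+$, $b=b_+$, $E=\mu-c_+-d_+$. For $x,\xi\geq0$,
\begin{align*}
\theta_1(x)&=b^{-1}(Ex-ax^2/2)+k_1+O(e^{-\delta x}),\\
\Theta_2(\xi)&=a^{-1}(E\xi-b\xi^2/2)+k_2+O(e^{-\delta\xi}),
\end{align*}
where $k_1$, $k_2$ and the remainders do not depend on $\mu$. The Fourier transform of $b^{-1/2}e^{i(Ex-ax^2/2)/b}$ is
\[
a^{-1/2}e^{iE^2/(2ab)-i\pi/4}e^{-i(E\xi-b\xi^2/2)/a}.
\]
Since $e_z$ and $\hat e_z$ are Gaussians centered at $x$ and at $\xi$, the assertion holds with $\Phi_1=E^2/(2ab)+{\rm const}$.

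In the other quadrants the same computation applies, with the corresponding $a_\pm$, $b_\pm$, $c_\pm$, $d_\pm$. It gives the factor $e^{-iE^2/(2ab)}$ for $g_3/g_2$, the factor $e^{iE^2/(2ab)}$ for $g_3/g_4$, and the factor $e^{-iE^2/(2ab)}$ for $g_1/g_4$, up to constant phases. So each $\Phi_j$ equals $E^2/(2ab)+{\rm const}$. It remains to compare their sum with \eqref{N}.
\end{proof}

Suppose that $\Phi(\mu)\in2\pi\mathbb Z$. Multiplying $f_j$ by unimodular constants, we can make all four factors $e^{i\Phi_j}$ equal to $1$. We then set $g=g_j$ on $\Omega_j$ and
\begin{equation}\label{v}
v_\mu=(2\pi)^{-1}\int g(z)e_zdz .
\end{equation}

\begin{lemma}\label{quasi}
If $\mu$ is large and $\Phi(\mu)\in2\pi\mathbb Z$, then $v_\mu\in L^2(\R)$, $\|v_\mu\|\geq c$ and $\|(Q-I/2)v_\mu\|\leq Ce^{-\delta\mu}$.
\end{lemma}

\begin{proof}
The difference $\Delta_j-\Delta$ is bounded on $\Omega_j$. So \eqref{gd} gives $|g(z)|\leq Ce^{-\delta|\Delta(z)|}$, whence $v_\mu\in L^2(\R)$. Put
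\[
p(z)=((Q-I/2)v_\mu,e_z)=(2\pi)^{-1}\int(Q-I/2)[z,z']g(z')dz' .
\]
By Lemma~\ref{decay}, $|p(z)|\leq Ce^{-\delta|\Delta(z)|}$. Outside a suitable annulus $c\mu\leq|z|\leq C\mu$ this is $O(e^{-\delta\mu-\delta|z|})$.

Let $z\in\Omega_j$ lie in the annulus. By Lemma~\ref{match}, $g(z')=g_j(z')+O(e^{-\delta|z|})$ for $|z'-z|\leq|z|/4$. Thus $g$ can be replaced by $g_j$ in the integral for $p(z)$ with an error $O(e^{-\delta|z|})$. By Lemma~\ref{loc}, where $\omega(z)\leq Ce^{-\delta|z|}$, so can $Q$ by $Q_j$. The resulting integral vanishes by \eqref{gj}. Hence $p(z)=O(e^{-\delta\mu-\delta|z|})$ everywhere, which gives the upper bound.

In the same way, $(v_\mu,e_z)=g_1(z)+O(e^{-\delta\mu})$ at $z=(0,\mu/b_++t)$ for fixed $t$. The modulus of $g_1$ at this point does not depend on $\mu$. As a function of $t$ it is the modulus of the Fourier transform of a nonzero function, so it is positive for some $t$. This gives the lower bound.
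\end{proof}

\medskip

{\bf 5.2.}
We now combine Lemma~\ref{quasi} with Theorem~\ref{det}.

\begin{theorem}\label{eig}
Let Assumption~\ref{as} hold, and let $\cN$ be polynomial \eqref{N}. Then
\[
\cN(E_n)=n-\tfrac12+O(e^{-\delta\sqrt n}),\qquad n\to\infty .
\]
For large $n$ the eigenvalue $e^{-E_n}$ is simple. If $\mu$ is the large root of $\cN(\mu)=n-1/2$, then $\Phi(\mu)\in2\pi\mathbb Z$, and $v_\mu/\|v_\mu\|$ differs from a corresponding normalized eigenfunction by $O(e^{-\delta\sqrt n})$ in $L^2(\R)$.
\end{theorem}

\begin{proof}
For $m\geq m_0$ let $t_m$ be the large root of $\cN(t)+s_0=m$. By Lemma~\ref{quasi}, one of the numbers $E_n$, which we denote $E_m'$, lies within $Ce^{-\delta t_m}$ of $t_m$. The gaps $t_{m+1}-t_m$ are of order $1/t_m$, so the $E_m'$ are distinct if $m_0$ is large. Let $\nu(E)$ and $\nu_1(E)$ be the counting functions of $\{E_n\}$ and of $\{E_m'\}$. The function $\nu-\nu_1$ is nondecreasing and integer-valued.

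By Cauchy's estimates, \eqref{JP} may be differentiated for real $\mu$. Together with \eqref{PN}, this gives
\[
\int F'(\mu-E)\nu(E)dE=\sum_nF(\mu-E_n)=\int F'(\mu-E)\cN(E)dE+o(1).
\]
On the other hand, for large $E$ outside exponentially small neighborhoods of the points $t_m$,
\[
\nu_1(E)=\lfloor\cN(E)+s_0\rfloor-m_0+1 .
\]
Since $\cN'(E)\to\infty$, the average of the fractional part of $\cN(E)+s_0$ with the weight $F'(\mu-E)$ tends to $1/2$. Therefore
\[
\lim_{\mu\to\infty}\int F'(\mu-E)(\nu(E)-\nu_1(E))dE=m_0-s_0-\tfrac12 .
\]
By monotonicity, $\nu-\nu_1$ equals this constant for all large $E$. Thus all large $E_n$ are among the $E_m'$ and are simple, and $E_m'=E_n$ with $n=m-s_0+1/2$. Hence $\cN(t_m)=n-1/2$, which proves the asymptotic formula.

For $\mu=t_m$, all eigenvalues of $Q$ other than $F(\mu-E_n)$ lie at distance at least $c/\mu$ from $1/2$. So the assertion on eigenfunctions follows from Lemma~\ref{quasi}.
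\end{proof}

\section{Hankel operators and the Airy formula}

Here we specialize the results of Sections~4 and 5.

\medskip

{\bf 6.1.}
Let $\sigma$ be as in subs.~1.1. In a smaller sector it has no zeros, so functions \eqref{UT} satisfy Assumption~\ref{as}. We have
\begin{gather*}
a_+=a_0,\quad a_-=a_\infty,\quad c_+=-\ln\gamma_0,\quad c_-=-\ln\gamma_\infty,\\
b_\pm=\pi,\quad d_\pm=-\ln2\pi,\quad\int(T-T_\infty)d\xi=\pi/12 .
\end{gather*}
With these values \eqref{N} becomes \eqref{NH}, and Theorems~\ref{det} and \ref{eig} give the following result.

\begin{theorem}\label{Hank}
Let $\sigma$ be positive on $\R_+$, holomorphic in a sector $|\arg\lambda|<\vartheta$, and satisfy \eqref{sig} there. Then the eigenvalues $e^{-E_n}$ of the Hankel operator \eqref{H} obey \eqref{BS} with polynomial \eqref{NH}. The function $\ln\det(I+e^\mu H)$ obeys \eqref{J} and \eqref{JP} with $U$, $T$ given by \eqref{UT}.
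\end{theorem}

Analyticity is needed only for the size of the remainder in \eqref{BS}.

\begin{corollary}
Let $\sigma$ be continuous and strictly positive on $\R_+$ and satisfy \eqref{sig} for real $\lambda$. Then $\cN(E_n)=n-1/2+o(1)$.
\end{corollary}

\begin{proof}
Put $U_0(x)=\ln(e^{a_+x+c_+}+e^{-a_-x+c_-})$. For a small $\kappa>0$ the continuous function $(U-U_0)\cosh\kappa x$ tends to zero at infinity. Given $\ve>0$, we approximate it uniformly within $\ve$ by its convolution $G$ with a narrow Gaussian. The functions $U^\pm=U_0+(G\pm\ve)/\cosh\kappa x$ satisfy Assumption~\ref{as}, and $U^-\leq U\leq U^+$. The corresponding polynomials \eqref{N} differ from $\cN$ by constants of size $O(\ve)$. Since $H$ is monotone in $\sigma$, the variational principle and Theorem~\ref{eig} give $\limsup|\cN(E_n)-n+1/2|\leq C\ve$.
\end{proof}

\begin{example}
By subs.~7.2 of \cite{Y}, the matrix with entries $\int_{-1}^1y^{j+l}(1-y^2)^\alpha dy$ is unitarily equivalent to a Hankel operator \eqref{H}. After a dilation, its sigma-function is $(4\lambda)^\alpha(1+\lambda)^{-2\alpha}$. Thus $a_j=\alpha$, $\gamma_j=4^\alpha$, and the integral in \eqref{NH} equals $-\alpha\pi^2/3$. Hence
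\[
\cN(E)=\frac{(E+\ln(2\pi4^\alpha))^2}{\pi^2\alpha}-\frac1{12\alpha}-\frac\alpha4,
\]
which yields \eqref{Cat}.
\end{example}

\medskip

{\bf 6.2.}
Let $L(x)=\ln(2\cosh(x/2))$. We first evaluate functional \eqref{E} on $L$.

\begin{lemma}\label{EA}
For $k>0$, function \eqref{Ak} equals $2\zeta(3)/(\pi^2k)+4\cE_{\pi k}[L]$.
\end{lemma}

\begin{proof}
We have $L=\frac12|x|*L''$ and $\int L''(x)e^{-ix\xi}dx=\pi\xi/\sinh\pi\xi$. By Parseval's identity and \eqref{ell2},
\[
\cE_b[L]=\frac1{8\pi^2b}\int\frac{\pi^2}{\sinh^2\pi\xi}\sum_{n=1}^\infty\frac2{\xi^2+y_n^2}\,d\xi,\qquad y_n=\frac{2\pi n}b,
\]
where the finite part is taken at $\xi=0$. The integrand is even, so this is the integral over a line slightly above $\R$. We expand $\pi^2/\sinh^2\pi\xi=\sum_{m\in\mathbb Z}(\xi-im)^{-2}$. On such a line the double series is absolutely integrable, and by residues
\[
\int\frac{d\xi}{(\xi-im)^2(\xi^2+y_n^2)}=-\frac\pi{y_n(y_n+|m|)^2}.
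\]
For $b=\pi k$ this gives
\[
4\cE_{\pi k}[L]=-\frac{k^2\zeta(3)}{8\pi^2}-\frac{k^2}{\pi^2}\sum_{n,m\geq1}\frac1{n(2n+km)^2}.
\]
Expanding the logarithm and $(e^{kx}-1)^{-1}$ in series, we see that the integral in \eqref{Ak} equals the last sum with the opposite sign.
\end{proof}

\begin{theorem}\label{AiT}
Let $k,u,v>0$, and let $A$ be operator \eqref{A} with $U(x)=uL(x)$, $T(\xi)=vL(2\pi k\xi)$. Put
\[
{\sf C}=\frac2{\pi^2kuv},\qquad{\sf B}=\frac{4-u^2-v^2}{6kuv}+\frac{kuv}{24},\qquad{\sf A}=\frac{u^2{\sf A}(vk)+v^2{\sf A}(uk)}2 .
\]
Then $P(\mu)={\sf C}\mu^3/3+{\sf B}\mu+{\sf A}$, and the Taylor coefficients of $\det(I+\kappa A)$ satisfy
\[
Z_N={\sf C}^{-1/3}e^{\sf A}\Ai\big({\sf C}^{-1/3}(N-{\sf B})\big)\big(1+O(e^{-\delta\sqrt N})\big).
\]
In particular, formula \eqref{Airy} holds for integral \eqref{Z}.
\end{theorem}

\begin{proof}
Here $a_\pm=u/2$ and $b_\pm=\pi kv$. Since
\[
\int e^{-sL(x)}dx=\frac{\Gamma(s/2)^2}{\Gamma(s)}=\frac4s\Big(1-\frac{\pi^2s^2}{24}+\frac{\zeta(3)s^3}4+O(s^4)\Big),
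\]
the residue in \eqref{P} equals
\[
\frac{{\sf C}\mu^3}3+\frac{4-u^2-v^2}{6kuv}\,\mu+\frac{\zeta(3)(u^3+v^3)}{\pi^2kuv}.
\]
Further, $\beta(a_++a_-)=kuv/24$. A change of variables in \eqref{E} shows that $\cE_{b_\pm}[U]=u^2\cE_{\pi kv}[L]$ and $\cE_{a_\pm}[T]=v^2\cE_{\pi ku}[L]$. Now Lemma~\ref{EA} gives the formula for $P$, and Corollary~\ref{coef} gives that for $Z_N$.

Let $u=v=1$. After a dilation, $A$ has the kernel
\[
\frac{\sqrt{s(x)s(y)}}{2\cosh((x-y)/2)},\qquad s(x)=\frac1{4\pi\cosh(kx/2)} .
\]
By Cauchy's determinant formula,
\[
\det\Big[\frac1{2\cosh((x_i-x_j)/2)}\Big]_{i,j=1}^N=2^{-N}\prod_{i<j}\tanh^2\frac{x_i-x_j}2 .
\]
Hence Fredholm's expansion identifies $Z_N$ with \eqref{Z}.
\end{proof}

For integer $u$, $v$ the coefficients $\sf A$, $\sf B$, $\sf C$ are those predicted in \cite{MN}.

\begin{thebibliography}{99}

\bibitem{ABJM} O.~Aharony, O.~Bergman, D.~L.~Jafferis and J.~Maldacena, {\em $\mathcal N=6$ superconformal Chern--Simons-matter theories, M2-branes and their gravity duals}, J. High Energy Phys. {\bf 10} (2008), 091.

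\bibitem{CT} J.~M.~Combes and L.~Thomas, {\em Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. {\bf 34} (1973), 251--270.

\bibitem{FHM} H.~Fuji, S.~Hirano and S.~Moriyama, {\em Summing up all genus free energy of ABJM matrix model}, J. High Energy Phys. {\bf 08} (2011), 001.

\bibitem{GHM} A.~Grassi, Y.~Hatsuda and M.~Mari\~no, {\em Topological strings from quantum mechanics}, Ann. Henri Poincar\'e {\bf 17} (2016), 3177--3235.

\bibitem{HH} M.~Hanada, M.~Honda, Y.~Honma, J.~Nishimura, S.~Shiba and Y.~Yoshida, {\em Numerical studies of the ABJM theory for arbitrary $N$ at arbitrary coupling constant}, J. High Energy Phys. {\bf 05} (2012), 121.

\bibitem{HO} Y.~Hatsuda and K.~Okuyama, {\em Probing non-perturbative effects in M-theory}, J. High Energy Phys. {\bf 10} (2014), 158.

\bibitem{KWY} A.~Kapustin, B.~Willett and I.~Yaakov, {\em Nonperturbative tests of three-dimensional dualities}, J. High Energy Phys. {\bf 10} (2010), 013.

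\bibitem{KM} R.~Kashaev and M.~Mari\~no, {\em Operators from mirror curves and the quantum dilogarithm}, Comm. Math. Phys. {\bf 346} (2016), 967--994.

\bibitem{KMZ} R.~Kashaev, M.~Mari\~no and S.~Zakany, {\em Matrix models from operators and topological strings, 2}, Ann. Henri Poincar\'e {\bf 17} (2016), 2741--2781.

\bibitem{KS} R.~Kashaev and S.~Sergeev, {\em Spectral equations for the modular oscillator}, Rev. Math. Phys. {\bf 30} (2018), 1840009.

\bibitem{LST} A.~Laptev, L.~Schimmer and L.~A.~Takhtajan, {\em Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves}, Geom. Funct. Anal. {\bf 26} (2016), 288--305.

\bibitem{MP} M.~Mari\~no and P.~Putrov, {\em ABJM theory as a Fermi gas}, J. Stat. Mech. (2012), P03001.

\bibitem{MN} S.~Moriyama and T.~Nosaka, {\em Partition functions of superconformal Chern--Simons theories from Fermi gas approach}, J. High Energy Phys. {\bf 11} (2014), 164.

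\bibitem{PY} A.~Pushnitski and D.~Yafaev, {\em Asymptotic behavior of eigenvalues of Hankel operators}, Int. Math. Res. Not. (2015), no.~22, 11861--11886.

\bibitem{W1} H.~Widom, {\em Asymptotic behavior of the eigenvalues of certain integral equations. II}, Arch. Rational Mech. Anal. {\bf 17} (1964), 215--229.

\bibitem{W2} H.~Widom, {\em Hankel matrices}, Trans. Amer. Math. Soc. {\bf 121} (1966), 1--35.

\bibitem{Y} D.~R.~Yafaev, {\em Quasi-diagonalization of Hankel operators}, J. Anal. Math. {\bf 133} (2017), 133--182. References are to the arXiv version of March 2014.

\end{thebibliography}

\end{document}
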